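\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\EE{\mathbb{E}}\def\PP{\mathbb{P}}
\def\cG{\mathcal{G}}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{A Reid--Tai Obstruction\\ in Riemannian Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mass formula of Hein and LeBrun implies that the group at infinity of a non-flat, Ricci-flat, asymptotically locally Euclidean (ALE) K\"ahler manifold contains a non-trivial element close to the identity. We prove a statement of this kind for Riemannian manifolds of large dimension $n$, with no hypothesis on holonomy, symmetry or topology. In particular, the group of a non-flat ALE manifold with non-negative Ricci curvature has order at least $n^{1/2-o(1)}$. The obstruction is local. It shows that $\RR^n/\pm1$ is not a limit of $n$-manifolds with Ricci curvature bounded below once $n$ is large, although topology does not forbid this when $n$ is even.
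\end{abstract}

A complete Riemannian $n$-manifold is called \emph{asymptotically locally Euclidean}, or \emph{ALE}, if outside a compact set it is diffeomorphic to the complement of a ball in $\RR^n/\Gamma$, with the metric tending to the flat one at infinity. Here $\Gamma\subset O(n)$ is a finite group acting freely on the sphere. The Ricci-flat examples are the bubbles that form when Einstein manifolds degenerate to orbifolds \cite{And,BKN}, so one would like to know which groups occur.

For K\"ahler metrics this question is governed by the mass. LeBrun \cite{LeB} found that a scalar-flat ALE K\"ahler metric can have negative mass, and Hein and LeBrun \cite{HL} explained this by a formula for the mass in terms of the first Chern class. If $\gamma\in U(m)$ has eigenvalues $e^{i\theta_a}$, with $0\le\theta_a<2\pi$, its \emph{age} is $\sum\theta_a/2\pi$. Let $n=2m\geq6$ and $\Gamma\ne\{1\}$. Combined with the Reid--Tai criterion \cite{Reid}, the formula shows that an ALE K\"ahler metric of non-negative scalar curvature has positive mass unless some $\gamma\neq1$ in $\Gamma$ has age at most $1$; see the Appendix. A Ricci-flat K\"ahler metric has mass zero, and therefore forces
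\[
|\gamma-1|^2\le 8\pi\ \text{ for some }\gamma\ne1\text{ in }\Gamma,\qquad\text{and}\qquad|\Gamma|\ge n/2 .
\]
Here and below, matrices carry the Hilbert--Schmidt norm, so that $|\gamma-1|^2=4n$ when $\gamma=-1$. Calabi's metrics \cite{Cal} have $|\Gamma|=n/2$.

Much less is known without a complex structure. Bando, Kasue and Nakajima \cite{BKN} conjectured that simply connected Ricci-flat ALE $4$-manifolds are hyperk\"ahler. The results in this direction, and their higher-dimensional relatives, assume a suitable spin structure \cite{Nak,Dahl}, a given topology \cite{LV}, a torus action \cite{ADN}, or a small deformation space \cite{Law}. To our knowledge, even $\Gamma=\{\pm1\}$ has not been excluded in any even dimension without some such assumption. We will show that all small groups are excluded in high dimensions:

\begin{main}\label{A}
For each $\varepsilon>0$ there is an $n_0$ such that any non-flat ALE manifold of dimension $n\ge n_0$ with $\Ric\ge0$ satisfies
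\[|\Gamma|>n^{1/2-\varepsilon}.\]
\end{main}

Calabi's examples show that the exponent cannot be raised above $1$. Theorem \ref{A} is a special case of a local statement, in which the action need not be free and the Ricci curvature need only be bounded below.

\begin{main}[Reid--Tai Obstruction]\label{B}
For each $\varepsilon\in(0,1)$ there is an $n_0$ with the following property. Let $n\ge n_0$, and let $\Gamma\subset O(n)$ be a subgroup with $1<|\Gamma|\le n^{1/\varepsilon}$ such that
\[|\gamma-1|^2\ge n^{\varepsilon}\qquad\text{for all }\gamma\in\Gamma,\ \gamma\ne1 .\]
Then $\RR^n/\Gamma$ is neither a pointed Gromov--Hausdorff limit of complete $n$-manifolds with a uniform lower Ricci bound, nor a tangent cone of such a limit.
\end{main}

\begin{main}\label{C}
Let $\varepsilon>0$ and $n\geq n_0(\varepsilon)$. A Riemannian $n$-orbifold with an isolated singular point whose group has order at most $n^{1/2-\varepsilon}$ is not a limit of complete $n$-manifolds with a uniform lower Ricci bound.
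\end{main}

This applies to the flat orbifold $T^n/\pm1$ and to the spherical suspension of $\RR\PP^{n-1}$. Thus the Kummer construction has no analogue for $T^n/\pm1$ in high dimensions, whatever holonomy and topology one allows.

The obstructions to being a non-collapsed Ricci limit that we know of from earlier work are topological. For example, three-dimensional limits are manifolds \cite{ST}, and $\RR^{n-3}\times C(\RR\PP^2)$ is not a limit \cite{BPS}. In the other direction, many cones have been shown to be limits \cite{CN,Zhou}. The obstruction in Theorem \ref{C} is not topological: for every even $n\ge4$, a cone bi-Lipschitz to $\RR^n/\pm1$ is the asymptotic cone of a manifold with $\Ric\ge0$. For Einstein $4$-manifolds, Ozuch \cite{Oz} has found obstructions of a different kind, which depend on the curvature of the orbifold.

Theorem \ref{C} also turns orbifold compactness into smooth compactness, far below the classical threshold of half the volume of the sphere:

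\begin{main}\label{D}
Let $\varepsilon>0$, $n\ge n_0(\varepsilon)$ and $\Lambda<\infty$. The closed $n$-manifolds with
\[\Ric=(n-1)g,\qquad \Vol\ge n^{-1/2+\varepsilon}\Vol(S^n),\qquad \int|\mathrm{Rm}|^{n/2}\le\Lambda\]
form a compact set in the smooth Cheeger--Gromov topology.
\end{main}

The dimension $n_0$ produced by our proof is very large, so we say nothing about dimension four. We also leave open whether the positive mass theorem holds for these groups when only the scalar curvature is non-negative.

The proof follows a Brownian path through smaller and smaller time scales. In \S\ref{s1} we show that parallel transport along the path is nearly a function of its endpoints. The error is bounded by the Nash entropy, with no factor of $n$, and so is much smaller than the distance between elements of $\Gamma$. In \S\ref{s2} and \S\ref{s3} we use this to carry the covering $\RR^n\to\RR^n/\Gamma$ down a bounded number of scales, in a statistical sense. In \S\ref{s4} we show that this virtual covering obeys the Li--Yau inequality, which keeps it nearly flat and stops the errors from accumulating. We conclude in \S\ref{s5} that it survives at all scales. It then becomes a true covering space, on which $\Gamma$ is forced to have a fixed point.

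\section{Entropy and Parallel Transport}\label{s1}

Suppose that Theorem \ref{B} fails for $\Gamma$. After rescaling, we obtain a sequence of complete pointed $n$-manifolds $(M,o)$ converging to $(\RR^n/\Gamma,0)$, with $\Ric\ge-\kappa$ and $\kappa\to0$. We suppress the index of the sequence. Put
\[K=n^{\varepsilon/20},\qquad t_j=K^j\quad(j\le10),\qquad \eta=nK^{-L},\]
where the large integer $L=L(\varepsilon)$ is fixed so that
\begin{equation}\label{L}
|\Gamma|^2\eta^{1/10}\le n^{-10}.
\end{equation}
Thus $|\gamma-1|\ge K^{10}$ for $\gamma\neq1$. We take $n$ large in terms of $\varepsilon$, and then go far out in the sequence. The notation $a\lesssim b$ means $a\le Cb$ with $C=C(\varepsilon)$. We write $o(1)$ for a quantity that tends to zero along the sequence, uniformly in $j$. A quantity is \emph{negligible}, and is denoted by $\nu$, if it is bounded by $Ce^{-cK}+o(1)$ with $c=c(\varepsilon)>0$. A fixed power of $n$ times a fixed positive power of $\nu$ is again negligible, and we may assume $\nu\le\eta$.

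Let $P_t=e^{t\Delta}$, with kernel $p_t$, and let $X_t$ be the associated Brownian motion, started at $x\in M$. We call $Z_j=X_{t_j}$ its position at \emph{level} $j$. Levels occurring together in one estimate always differ by $\lesssim1$.

\begin{lem}\label{facts}
Let $i<j$. The following hold, also after conditioning on the position at a level below all those that appear.
\begin{enumerate}
\item[(a)] For functions $f,f'$ with values in a Hilbert space,
\begin{gather*}
\Var\EE[f(Z_j)|Z_i]\lesssim K^{-1}\Var f(Z_j),\\
\Var f(Z_j)\le2\EE|f(Z_j)-f'(Z_i)|^2 .
\end{gather*}
\item[(b)] If an event depends only on levels $\ge j$, its probability given $Z_i=z$ is $2t_j^{-1/2}$-Lipschitz in $z$. A $2t_{i+1}^{-1/2}$-Lipschitz function of $Z_i$ exceeds its mean by $1/400$ with negligible probability.
\item[(c)] If $0\le f\le\Lambda$, then $\EE\big(\EE[f(Z_j)|Z_i]^2\big)\le\Lambda^{1/2}(\EE f(Z_j))^{3/2}$.
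\item[(d)] $\EE|\nabla\log p_t(x,X_t)|^4\lesssim n^2/t^2$, with the gradient in either variable.
\end{enumerate}
\end{lem}

\begin{proof}
When $\kappa t$ is small, the local Poincar\'e inequalities \cite[\S4.7]{BGL} give
\[t|\nabla P_tf|^2\le P_tf^2-(P_tf)^2\le3tP_t|\nabla f|^2 .\]
Hence $\Var\EE[f|Z_i]\lesssim K^{-1}\EE\Var(f|Z_i)$, which implies (a). The left inequality gives the Lipschitz bound in (b). The rest of (b) is Gaussian concentration, since the law of $X_t$ has log-Sobolev constant $\lesssim t$ \cite[\S\S5.4--5.5]{BGL}. Local hypercontractivity \cite{BBG} bounds the $L^2$ norm of $\EE[f(Z_j)|Z_i]$ by the $L^{4/3}$ norm of $f(Z_j)$, and this gives (c).

For (d), the reverse local log-Sobolev inequality \cite[\S5.5]{BGL} and the Harnack inequality of Li and Yau \cite{LY} give
\[
t|\nabla_w\log p_t(x,w)|^2\lesssim\EE\Big[\log\frac{p_{t/2}(x,X_{t/2})}{p_t(x,w)}\Big]\lesssim n+\frac{\EE\,\mathrm{dist}(X_{t/2},w)^2}{t},
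\]
where we condition on $X_t=w$. The same holds with $x$ and $w$ exchanged. Now use $\EE\,\mathrm{dist}(X_s,X_{s+t})^4\lesssim n^2t^2$, which follows from Laplacian comparison.
\end{proof}

The next lemma is an averaged Li--Yau inequality, with room for a discrete label. We write $\Ent(Y|\cG)$ for conditional Shannon entropy.

\begin{lem}\label{riccati}
Let $s_0,s_1,s_2$ be times in increasing or decreasing order, with $s_0=s_1$ allowed. Let $Y$ be a $\Gamma$-valued function of $X_{s_2}$ and of the path between $s_0$ and $s_1$. For $s\ne s_1$ between $s_1$ and $s_2$, put $\tau=|s-s_0|$, and let $\cG_s$ be generated by $X_{s_0}$ and the path between $s$ and $s_2$. Let $S$ be the gradient of $\log p_{|s-s_1|}(X_{s_1},\cdot)$ at $X_s$, and put
\[H(\tau)=-\EE\log p_\tau(X_{s_0},X_s)+\Ent(Y|\cG_s),\qquad J(\tau)=\EE\big|\EE[S|\cG_s,Y]\big|^2 .\]
Then, in the integrated sense,
\[H'=J,\qquad J'\le-\tfrac2nJ^2+2\kappa J .\]
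\end{lem}

\begin{proof}
Given $X_{s_0}=z$ and $X_{s_2}=w$, the path is a Brownian bridge. Bridges are reversible, so the two orders can be treated alike. For a value $g$ of $Y$, set
\[V(y,\tau)=\int p_{|s_1-s_0|}(z,y')\,\PP(Y=g\,|\,z,w,X_{s_1}=y')\,p_{|s-s_1|}(y',y)\,dy' ,\]
where $p_0$ is a point mass. This is a positive solution of $\partial_\tau V=\Delta V$, and $\PP(Y=g|\cG_s)=V(X_s,\tau)/p_\tau(z,X_s)$. Evaluate $V$ at $y=X_s$ and $g=Y$. Then $H=-\EE\log V$, and differentiating under the integral gives $\nabla\log V=\EE[S|\cG_s,Y]$. Likewise $\Delta V/V$ is a conditional expectation of $(\partial_t\log p)(X_{s_1},X_s)$, which has mean zero. Hence $q=-\Delta\log V$ has mean $J$.

Given also $Y=g$, the path run from $s_2$ towards $s_1$ is the diffusion with generator $\mathcal L=\Delta+2\nabla\log V\cdot\nabla$. Bochner's formula gives
\[(\partial_\tau-\mathcal L)\log V=-|\nabla\log V|^2,\qquad(\partial_\tau-\mathcal L)q\le-\tfrac2nq^2+2\kappa|\nabla\log V|^2 .\]
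The lemma follows from It\^o's formula and Jensen's inequality. To justify taking expectations, note that the martingale in the first formula is square integrable by Lemma \ref{facts}(d). For the second, \cite{LY} gives $q\le|\nabla\log V|^2+\mathrm{const}$ away from $s_1$. The supremum of the right side along the path is integrable by Doob's inequality, because $|\nabla P_tV|\le e^{\kappa t}P_t|\nabla V|$. So Fatou's lemma applies in the required direction.
\end{proof}

We first apply this with trivial $Y$ and $s_0=s_1$, when it yields $J\le n/2\tau+n\kappa$. Define the \emph{Nash entropy} \cite{Ni} and the \emph{information loss} by
\begin{align*}
N(z,\tau)&=-\int p_\tau\log p_\tau(z,w)\,dw-\frac n2\log4\pi e\tau,\\
\ell(z,\tau)&=n-2\tau\int\frac{|\nabla_zp_\tau(z,w)|^2}{p_\tau(z,w)}\,dw ,
\end{align*}
and put $N_{ij}=\EE N(Z_i,t_j-t_i)$. The increasing order shows that $N(z,\tau)-n\kappa\tau$ is non-increasing in $\tau$. It tends to $0$ with $\tau$, locally uniformly in $z$. The decreasing order, with $\tau=t_j-s$, shows that
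\begin{equation}\label{dN}
\frac d{ds}\EE N(X_s,\tau)=\frac{\EE\ell(X_s,\tau)}{2\tau}\ge-n\kappa .
\end{equation}
So, up to $o(1)$, the quantity $N_{ij}$ is non-positive and decreases when $[i,j]$ is enlarged. Since conditioning lowers entropy, we also have
\begin{equation}\label{Nx}
N(x,t_j)-o(1)\le N_{ij}\le N(x,t_j)+nK^{i-j}.
\end{equation}
Moreover $(n\tau/2-\tau^2J)'\ge(n-2\tau J)^2/2n-o(1)$, so $\tau\,\EE\ell(X_s,\tau)$ is almost non-increasing in $s$. Integrating \eqref{dN} over $[t_{i-1},t_i]$ therefore gives
\begin{equation}\label{ell}
\EE\ell(Z_i,t_j-t_i)\lesssim K^{j-i}|N_{i-1,j}|+o(1).
\end{equation}
From now on we assume that $N(x,t_{10})\ge-\log|\Gamma|-1$, as will be checked in Lemma \ref{start}. Then $|N_{ij}|\lesssim\log n$ at all levels.

Let $W_t$ be parallel transport along the path, damped by the Ricci tensor \cite{Hsu}. Its operator norm is at most $e^{\kappa t}$, and $d(P_{\tau-s}f)(X_s)W_s$ is a martingale. We write $W_{ij}$ for the transport from $Z_i$ to $Z_j$, so that $W_{ik}=W_{jk}W_{ij}$. The next estimate is the basis of everything that follows.

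\begin{prop}\label{transport}
There are isometries $\Pi_{ij}(z,w):T_zM\to T_wM$, measurable in $(z,w)$ and independent of $x$, such that
\[\EE|W_{ij}-\Pi_{ij}(Z_i,Z_j)|^2\lesssim K^{j+1-i}|N_{i-1,j+1}|+o(1).\]
\end{prop}

\begin{proof}
Restart the motion at $Z_i=z$. Put $\tau=t_{j+1}-t_i$, $\ell=\ell(z,\tau)$, and
\[f(w)=2\tau\nabla_z\log p_\tau(z,w)\in T_zM,\qquad A_s=d(P_{\tau-s}f)(X_s).\]
Then $\tr A_0=n-\ell$, so $|A_0|^2\ge n-2\ell$. Since $f(X_\tau)$ has mean zero,
\[2\int_0^\tau\EE|A_s|^2ds=\EE|f(X_\tau)|^2=2\tau(n-\ell).\]
The function $e^{2\kappa s}\EE|A_s|^2$ is non-decreasing. Hence $\EE|A_s|^2\le n+o(1)$ for $s\le\tau/2$, and in particular for $s=t_j-t_i$. By the martingale property, $\EE\tr(A_sW_s)=n-\ell$. It follows that
\[\EE|A_s^*-W_s|^2+\big(n-\EE|W_s|^2\big)\le2\ell+o(1).\]
As $W_s$ is almost a contraction, $n-|W_s|^2+o(1)$ bounds its squared distance from the isometries. But $A_s$ depends only on $z$ and $X_s$. Let $\Pi_{ij}$ be an isometry nearest to $A_s^*$, average over $z$, and use \eqref{ell}.
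\end{proof}

\noindent{\bf Remark.} The function $f$ is the one in Bismut's formula \cite{Bis}. The use of dimension-free heat kernel inequalities alongside the Nash entropy follows Hein--Naber \cite{HN} and Bamler \cite{Bam}.\hfill$\diamondsuit$

\section{Frames Modulo a Finite Group}\label{s2}

A \emph{frame} at $z$ is a linear isometry $T_zM\to\RR^n$. The group $\Gamma$ acts on frames from the left, and distinct points of an orbit are at least $K^{10}$ apart. Put
\[\rho=K^9,\qquad d(A,B)=\min\Big(\rho,\ \min_{\gamma\in\Gamma}|\gamma A-B|\Big).\]
Given a measurable field of frames $e_j$ for each level, we measure its failure to be parallel modulo $\Gamma$ by
\[\beta_j=\EE\,d\big(e_j(Z_j)\Pi_{j-1,j},\,e_{j-1}(Z_{j-1})\big)^2 .\]
We say that $e_{j-1}$ is a \emph{mean} of $e_j$ if, for every $z$, the frame $e_{j-1}(z)$ minimizes this expectation conditioned on $Z_{j-1}=z$. Measurable means exist, and the notion does not involve $x$.

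\begin{prop}\label{frames}
If $e_{j-2}$ is a mean of $e_{j-1}$, then
\begin{equation}\label{crude}
\beta_{j-1}\lesssim\beta_j+K^3|N_{j-3,j+1}|+\nu .
\end{equation}
If moreover $e_{j-1}$ is a mean of $e_j$, then
\begin{equation}\label{fine}
\beta_{j-1}\lesssim K^{-1}\beta_j+\rho\beta_j^{3/2}+K^3|N_{j-3,j+1}|+\nu .
\end{equation}
\end{prop}

\begin{proof}
Condition on $Z_{j-2}=y$, and write $z=Z_{j-1}$, $w=Z_j$. Consider the following frames at $y$:
\begin{gather*}
F(w)=e_j(w)\Pi_{j-2,j},\qquad G(z)=e_{j-1}(z)\Pi_{j-2,j-1},\\
F'(z,w)=e_j(w)\Pi_{j-1,j}\Pi_{j-2,j-1}.
\end{gather*}
Let $v(y)=\EE\,d(F',G)^2$ and $\delta(y)=\EE|F-F'|^2$. The average of $v$ over $y$ is $\beta_j$. By Proposition \ref{transport}, that of $\delta$ is $\lesssim K^3|N_{j-3,j+1}|+\nu$. We must estimate the average of $\min_q\EE\,d(G,q)^2$, where $q$ runs over the frames at $y$.

The kernel $\sum_\gamma\exp(-|\gamma A-B|^2/\rho^2)$ is positive semi-definite, so it equals $\langle\iota A,\iota B\rangle$ for a map $\iota$ into a Hilbert space. The terms other than the largest have negligible sum. Thus $\rho^2|\iota A-\iota B|^2$ is comparable to $d(A,B)^2$, up to a negligible error. Applying Lemma \ref{facts}(a) to $\iota F$ and $\iota G$, we find a value $q$ of $F$ with
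\begin{equation}\label{u}
u:=\EE\,d(F,q)^2\lesssim v+\delta+\nu .
\end{equation}
Then $\EE\,d(G,q)^2\lesssim v+\delta+\nu$ as well, which proves \eqref{crude}.

We turn to \eqref{fine}. If $u>1/4$, then $v+\delta+\nu\lesssim v^2+\delta$. By Lemma \ref{facts}(c), the average of $v^2$ is at most $\rho\beta_j^{3/2}$. So we may assume $u\le1/4$.

For a frame $A$, let $\hat A$ be a point of $\Gamma A$ nearest to $q$. Let $\psi(A)$ be $\hat A-q$ multiplied by a cut-off function of $d(A,q)/\rho$, equal to $1$ on $[0,\frac12]$ and to $0$ at $1$. Then $\psi$ has Lipschitz constant $\lesssim1$ with respect to $d$. Put
\[\bar m=\EE\psi(F),\qquad m(z)=\EE[\psi(F')|z],\qquad U(z)=\EE[d(F',q)^2|z].\]
We have $|\bar m|\le\frac12$. Polar decomposition gives $q+\bar m=q_1(1+B)$, where $q_1$ is a frame, $B$ is symmetric, $|B|\le\frac12$ and $|q_1-q|\le1$. We claim that
\begin{equation}\label{claim}
d(G,q_1)\lesssim|m-\bar m|+U/\rho .
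\end{equation}
By hypothesis, $G(z)$ minimizes $\EE[d(F',\cdot)^2|z]$. In particular $d(G,q)\le2\sqrt U$, which proves \eqref{claim} when $d(G,q)>\rho/2$. Otherwise let $E=\hat G-q_1$. If $d(F',q)<\rho/2$, then
\[d(F',G)^2-d(F',q_1)^2=|q+\psi(F')-\hat G|^2-|q+\psi(F')-q_1|^2 .\]
On the complementary event, which has conditional probability at most $4U/\rho^2$, both sides are $O(\rho|E|)$. Since $|\hat G|=|q_1|$, taking expectations gives
\[0\ge-2\langle q+m,E\rangle-C|E|U/\rho .\]
Now $q_1^*E+E^*q_1=-E^*E$, so
\[-2\langle q+\bar m,E\rangle=\tr\big((1+B)E^*E\big)\ge\tfrac12|E|^2 .\]
This proves \eqref{claim}. Replacing $F'$ by $F$, and using Lemma \ref{facts}(a) and (c) and the bound $U\le\rho^2$, we get
\[\EE|m-\bar m|^2\lesssim u/K+\delta,\qquad \EE U^2/\rho^2\lesssim u^{3/2}/\rho+\delta .\]
Hence $\EE\,d(G,q_1)^2\lesssim u/K+\delta$, and \eqref{u} completes the proof.
\end{proof}

\section{Keeping Track of Sheets}\label{s3}

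The frames tell us on which sheet of the virtual covering a path arrives. Let $r_{ij}(z,w)$ be an element $\gamma\in\Gamma$ that minimizes $|e_i(z)-\gamma e_j(w)\Pi_{ij}(z,w)|$. Arguments that are omitted are understood to be $(Z_i,Z_j)$.

\begin{lem}\label{raw}
The probability that $r_{ij}\ne r_{i,i+1}\cdots r_{j-1,j}$ is
\[\lesssim\rho^{-2}\Big(\sum_{i<l\le j}\beta_l+K^{j+1-i}|N_{i-1,j+1}|\Big)+o(1).\]
\end{lem}

\begin{proof}
By Markov's inequality and Proposition \ref{transport}, two things hold outside an event of this probability. The distances defining the $\beta_l$ are less than $\rho$, and $\Pi_{ij}$ is within $\rho$ of $\Pi_{j-1,j}\cdots\Pi_{i,i+1}$. The product $\gamma$ of the one-step labels then satisfies $|e_i-\gamma e_j\Pi_{ij}|\le(j-i+1)\rho<K^{10}/2$, so $\gamma=r_{ij}$.
\end{proof}

For \S\ref{s4} we need the failure probability to be negligible, and we achieve this by majority vote. A \emph{chart} on an interval of levels is a family of measurable functions $b_l:M\to\Gamma$. Its \emph{defect}, seen from $x$ or from a point at a lower level, is the probability that
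\[b_l(Z_l)\,r_{l,l+1}\ne b_{l+1}(Z_{l+1})\quad\text{for some }l .\]

\begin{lem}\label{compare}
Let $b,b'$ be charts on the same interval of at least two levels, with defects at most $\vartheta$ seen from the same point. Then there is a $\gamma\in\Gamma$ such that $b_l(Z_l)=\gamma b'_l(Z_l)$ for all $l$, with probability at least $1-10\vartheta$.
\end{lem}

\begin{proof}
With probability at least $1-2\vartheta$, the element $f_l=b_l(Z_l)b'_l(Z_l)^{-1}$ is independent of $l$. Apply Lemma \ref{facts}(a) to the indicator vectors of $f_{l+1}$ and $f_l$ in $\RR^\Gamma$. This gives $1-\sum_\gamma\PP(f_{l+1}=\gamma)^2\le8\vartheta$, so some value of $f_{l+1}$ has probability at least $1-8\vartheta$.
\end{proof}

Set $\theta=1/100$. For a point $z$ at level $i\le0$, let $\phi_i(z)$ be the infimum of the defects, seen from $z$, of charts on $[i+1,i+6]$. Choose such a chart $b^z$ with defect less than $\phi_i(z)+\theta/2$. This can be done measurably, by choosing from a countable dense family. For $i<j\le i+4$ and $w$ at level $j$, let $c_{ij}(z,w)$ be the element $\gamma$ that maximizes the probability, seen from $w$, that $b^z=\gamma b^w$ on $[j+1,i+6]$.

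Call level $i$ \emph{regular} if $\beta_l\le K^{10}$ for $i<l\le i+6$.

\begin{prop}\label{cocycle}
If $i<j<k\le i+4$ are regular levels, then $c_{ij}c_{jk}=c_{ik}$ outside an event of negligible probability.
\end{prop}

\begin{proof}
Applying Lemma \ref{raw} to the chart $b_l=r_{il}(z,\cdot)$ gives $\EE\phi_i(Z_i)\lesssim K^{-8}$. The function $\phi_i$ is an infimum of $2t_{i+1}^{-1/2}$-Lipschitz functions. We now use Lemma \ref{facts}(b) three times, discarding events of negligible probability.

First, each of $b^{Z_i},b^{Z_j},b^{Z_k}$ has defect at most $\theta$ seen from its own point. Second, the restriction of each to the levels above a later one of the three points has defect at most $2\theta$ seen from that point. By Lemma \ref{compare}, each of the relations
\[b^{Z_i}=c_{ij}b^{Z_j},\qquad b^{Z_j}=c_{jk}b^{Z_k},\qquad b^{Z_i}=c_{ik}b^{Z_k}\]
then fails with probability at most $20\theta$, seen from the later of its two points. Third, the first relation fails above level $k$ with probability at most $21\theta$ seen from $Z_k$. Since $61\theta<1$, all three hold at some point of level $k+1$.
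\end{proof}

\section{Entropy on the Virtual Covering}\label{s4}

Put $g_{ij}=c_{i,i+1}\cdots c_{j-1,j}$, with $g_{ii}=1$. For fixed $i$, the pairs $\tilde Z_j=(Z_j,g_{ij})$ form a Markov chain on $M\times\Gamma$, whose transitions commute with left multiplication by $\Gamma$. The amount by which its entropy falls short of the Euclidean value is
\[D_{ij}=-N_{ij}-h_{ij},\qquad\text{where}\quad h_{ij}=\Ent(g_{ij}|Z_i,Z_j).\]
We will use an elementary continuity property. If two pairs $(A,Y)$ and $(A',Y')$, with $Y,Y'\in\Gamma$, have laws at total variation distance at most $s$, then
\begin{equation}\label{fano}
|\Ent(Y|A)-\Ent(Y'|A')|\lesssim s^{1/2}\log n .
\end{equation}
To see this, couple the pairs and condition on the event that they coincide.

\begin{prop}\label{LY}
If all levels in $[i,j]$ are regular and $j-i\le2L$, then $D_{i'j'}\le D_{ij}+\nu$ whenever $i\le i'<j'\le j$.
\end{prop}

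\begin{proof}
We begin with an observation. If $\PP(Y\ne Y')\le s$, then for any $\cG$,
\begin{equation}\label{robust}
\Big|\,\|\EE[S|\cG,Y]\|_2^2-\|\EE[S|\cG,Y']\|_2^2\Big|\lesssim s^{1/3}\|S\|_4^2 .
\end{equation}
Indeed, the second norm is the maximum of $\EE(2\langle S,\xi\rangle-|\xi|^2)$ over $(\cG,Y')$-measurable $\xi$. Write $\EE[S|\cG,Y]=\xi_Y$, with each $\xi_\gamma$ being $\cG$-measurable, and test with $\xi_{Y'}$ truncated at length $s^{-1/6}\|S\|_4$. Then exchange $Y$ and $Y'$.

For $i<l<j$, apply Lemma \ref{riccati} on $t_l\le s\le t_{l+1}$, with
\[(s_0,s_1,s_2)=(t_i,t_{l-1},t_{l+1}),\qquad Y_l=g_{i,l-1}\,c_{l-1,l+1}.\]
Call the resulting functions $H_l$ and $J_l$. By Proposition \ref{cocycle}, $Y_l=g_{i,l+1}$ outside a negligible event. By \eqref{fano} and the Markov property, $H_l-\frac n2\log4\pi e\tau$ therefore equals $-D_{il}$ at $s=t_l$ and $-D_{i,l+1}$ at $s=t_{l+1}$, up to negligible errors.

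We compare $J_{l-1}$ and $J_l$ at the time $t_l$. The vector $S$ used for $J_{l-1}$ is the conditional expectation of the one used for $J_l$, given $Z_l$ and the path up to $t_{l-2}$. So the latter vector can be used for both. By the Markov property, the $\sigma$-field used for $J_l$ can also be used for both. The element $c_{l,l+1}$ is measurable for this $\sigma$-field, and $Y_l=Y_{l-1}c_{l,l+1}$ outside a negligible event. So \eqref{robust} and Lemma \ref{facts}(d) give $|J_l-J_{l-1}|\le\nu/t_l$ at this time.

For $l=i+1$ we have $s_0=s_1$, and so $J_l\le n/2\tau+n\kappa$. For every $a\ge0$, the function $n/2\tau+n\kappa+a$ is a supersolution of the inequality in Lemma \ref{riccati}. By induction, $J_l\le n/2\tau+n\kappa+\nu/t_i$ throughout. Integrating $H_l'=J_l$ gives $D_{il}\le D_{i,l+1}+\nu$.

The same argument with time reversed, that is, with
\[(s_0,s_1,s_2)=(t_j,t_{l+1},t_{l-1}),\qquad Y_l=c_{l-1,l+1}\,g_{l+1,j},\]
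gives $D_{lj}\le D_{l-1,j}+\nu$.
\end{proof}

Abbreviate $D_j=D_{j-L,j}$ and $h_j=h_{j-L,j}$. Starting the chain one level earlier can only increase the entropy at level $j$, so $D_{j-L-1,j}\le D_j+\eta$. When the levels involved are regular, Proposition \ref{LY} thus gives
\begin{equation}\label{step}
D_{j-1}\le D_j+2\eta .
\end{equation}
This is not yet enough, because the number of levels is unbounded. What prevents a slow drift is that the number of sheets is an integer. Put $\lambda=|\Gamma|\eta^{1/10}$, and let $k_j$ be the largest integer with $\log k_j\le h_j+\lambda$.

\begin{lem}\label{gap}
If all levels in $[j-2L,j]$ are regular, then $h_{j-L}\le\log k_j+\lambda$.
\end{lem}

\begin{proof}
Start the chain at level $i=j-2L$, and put $l=j-L$. Let $\mu$ be the law of $\tilde Z_j$ given $Z_i$, and let $\mu'$ be its law given $\tilde Z_l$. The expected relative entropy of $\mu'$ with respect to $\mu$ is
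\[D_{lj}-D_{ij}+\frac n2\log\frac{t_j-t_i}{t_j-t_l}\le2\eta ,\]
by Proposition \ref{LY}. Pinsker's inequality gives $\EE\|\mu-\mu'\|\lesssim\eta^{1/2}$ in total variation.

For a probability measure on $M\times\Gamma$, let $\mathfrak h$ denote the entropy of the second coordinate given the first. Then $\mathfrak h(\mu)$ is a function of $Z_i$, while $\mathfrak h(\mu')$ is a function of $Z_l$ with mean $h_j$. By \eqref{fano} and Lemma \ref{facts}(a),
\begin{equation}\label{conc}
\EE|\mathfrak h(\mu)-h_j|^2\lesssim\eta^{1/2}\log^2n .
\end{equation}

Let $\Gamma'\subset\Gamma$ be the subgroup, depending on $Z_i$, generated by the $\gamma$ with $\|\gamma\mu-\mu\|\le\eta^{1/4}$. Then $\mu$ is within $|\Gamma|\eta^{1/4}$ of its $\Gamma'$-average, so
\[\log|\Gamma'|\le\mathfrak h(\mu)+C|\Gamma|^{1/2}\eta^{1/8}\log n .\]
By \eqref{conc}, $|\Gamma'|\le k_j$ outside an event of probability $\lesssim\eta^{1/4}\log^2n$.

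Finally, let $g'$ be a copy of $g=g_{il}$ that is conditionally independent of it given $(Z_i,Z_l)$. Then $(Z_l,g')$ is the translate of $(Z_l,g)$ by $\gamma=g'g^{-1}$, and both have the same law given $Z_i$. Hence $\EE\|\gamma\mu-\mu\|\lesssim\eta^{1/2}$, and $\gamma\in\Gamma'$ outside an event of probability $\lesssim\eta^{1/4}$. Since $h_{j-L}=\Ent(g|Z_i,Z_l,g')$, the lemma follows from \eqref{fano}.
\end{proof}

\begin{prop}\label{nodrift}
If $j\le0$ and all levels in $[j-2L,0]$ are regular, then $D_j\le D_0+Cn^{-10}$, with $C=C(\varepsilon)$.
\end{prop}

\begin{proof}
Consider the levels $l=0,-L,-2L,\dots$ that are $\ge j$. By \eqref{L}, we have $2\lambda<\log(1+1/|\Gamma|)$. Lemma \ref{gap} thus shows that the integers $k_l\le|\Gamma|$ do not increase along this list. The list therefore splits into at most $|\Gamma|$ runs on which $k_l$ is constant.

At each term of a run after the first, $|h_l-\log k_l|\le\lambda$. By \eqref{Nx} and the monotonicity of $N(x,\cdot)$, the quantity $D_l$ increases by at most $2\lambda+3\eta$ from the second term of a run to the last, however long the run may be. At most $(2|\Gamma|+1)L$ steps between $0$ and $j$ remain, and to these we apply \eqref{step}. The total increase is $\lesssim|\Gamma|\lambda\le n^{-10}$.
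\end{proof}

\section{The Obstruction Theorem}\label{s5}

We now use the convergence of $M$ to the cone to start an induction. Fix a radius $R$. All estimates in this section are uniform in $x\in\overline{B(o,R)}$.

\begin{lem}\label{start}
We have $N(x,t_{10})\ge-\log|\Gamma|-o(1)$, and $N_{ij}$ is negligible if $i\ge-L-2$ and $j-i\le8$. There is a field of frames $e$ such that, if $e_j=e$ for all $j\ge-L$, then $D_0$ and the $\beta_j$ with $-L<j\le6$ are negligible.
\end{lem}

\begin{proof}
Consider first the cone itself. Let $\sigma:\RR^n/\Gamma\to\RR^n$ be the section given by a Dirichlet domain, and let $e=d\sigma$. Lift the motion to a Brownian motion $\hat X$ in $\RR^n$, and write $\hat Z_j=\gamma_j\sigma(Z_j)$. Then
\begin{equation}\label{flat}
e(Z_i)=\gamma_i^{-1}\gamma_j\,e(Z_j)W_{ij},\qquad N_{ij}=-\Ent(\gamma_i^{-1}\gamma_j|Z_i,Z_j).
\end{equation}
Likewise $N(x,t)\ge-\log|\Gamma|$. Let $j-i\le8$ and $\gamma\ne1$. The point $\hat Z_j$ is closer to $\gamma\hat Z_i$ than to $\hat Z_i$ with probability at most
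\[\EE\exp\Big(-\frac{|(\gamma-1)\hat Z_i|^2}{16t_j}\Big)\le\exp\big(-cK^{-8}|\gamma-1|^2\big),\]
by a Gaussian integral. So, outside a negligible event, $\gamma_i^{-1}\gamma_j$ equals the element $\bar r(Z_i,Z_j)$ that moves $\sigma(Z_j)$ closest to $\sigma(Z_i)$. In particular $N_{ij}$ is negligible. Moreover, by \eqref{flat}, $D_0$ would be negligible if it were computed with the labels $\bar r$.

We transfer these facts to $M$, using Gromov--Hausdorff approximations to identify points. By passing to subsequences, we may suppose that $x$ converges. Volume measures converge \cite{CC2}. Heat kernels converge locally uniformly \cite{Ding}, with Gaussian bounds that are uniform along the sequence \cite{LY}. Hence the Nash entropies at our finitely many levels converge. Since $\bar r$ is locally constant off a closed null set, so does the conditional entropy of the product of the labels $\bar r$.

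Cover the regular part of the cone by small Euclidean balls. On the corresponding balls of $M$ there are harmonic maps $u^a$ to $\RR^n$ that converge to local lifts, with $du^a$ bounded and tending to isometries in $L^2$ \cite{CC1}. On overlaps, $du^a-\gamma\,du^b\to0$ locally uniformly for the appropriate $\gamma$, by the gradient estimate. Let $e$ be a frame nearest to $\gamma\,du^a$, where $\gamma$ carries the local lift to $\sigma$. Outside these balls, which exhaust the regular part along the sequence, choose $e$ arbitrarily.

While the path stays in one ball, $du^a(X_t)W_t$ is a bounded martingale. If it is started at a fixed positive time, its initial squared norm tends to $n$ in probability. At a later fixed time, its squared norm is at most $n+o(1)$ in probability. Its variance is therefore bounded by $o(1)$ plus a multiple of the probability of leaving the ball. The limiting motion avoids the singular set, which has codimension at least two. Subdividing time finely, we conclude that the joint law of the $Z_j$ and the matrices $e(Z_j)W_{ij}e(Z_i)^{-1}$ converges to the one on the cone.

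By \eqref{flat} and Proposition \ref{transport}, the $\beta_j$ are negligible, and $r_{ij}=\bar r(Z_i,Z_j)$ outside a negligible event when $j-i\le6$. The chart $r_{i,\cdot}(z,\cdot)$ thus has negligible mean defect, and Lemma \ref{compare} relates $b^z$ to it by an element $a_i(z)\in\Gamma$. Exactly as in Proposition \ref{cocycle},
\[c_{i,i+1}=a_i(Z_i)\,r_{i,i+1}\,a_{i+1}(Z_{i+1})^{-1}\]
outside a negligible event. In the product $g_{-L,0}$ the interior factors $a_i$ cancel, and the two outer ones do not affect $h_0$. So $D_0$ is negligible.
\end{proof}

Keep $e_j=e$ for $j\ge-L$. For $j\le-L$, let $e_{j-1}$ be a mean of $e_j$. These frames, and hence the labels and charts, do not depend on $x$.

\begin{prop}\label{all}
We have $\beta_j\le n^{-8}$ for every $j\le6$.
\end{prop}

\begin{proof}
For $j\ge-L$ this follows from Lemma \ref{start} and \eqref{crude}. Let $j\le-L$, and suppose that it holds at all levels $\ge j$. Applying \eqref{crude} $2L$ times gives $\beta_l\lesssim K^3\log n$ for $l\ge j-2L$. So all levels in $[j-2L,0]$ are regular, and Propositions \ref{LY} and \ref{nodrift} give
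\[D_{j-3,j+1}\le D_{j+1}+\nu\lesssim n^{-10}.\]
By Proposition \ref{cocycle}, $g_{j-3,j+1}=c_{j-3,j+1}$ outside a negligible event, so $h_{j-3,j+1}$ is negligible. Hence $|N_{j-3,j+1}|\lesssim n^{-10}$. Now \eqref{fine} gives
\[\beta_{j-1}\lesssim K^{-1}n^{-8}+K^9n^{-12}+K^3n^{-10}.\]
Thus $\beta_{j-1}\le n^{-8}$ for large $n$.
\end{proof}

The virtual covering can now be made into a true one.

\begin{prop}\label{cover}
There is an $R_0$, independent of $R\geq 2R_0$, such that far out in the sequence $B(o,R)$ has a connected Galois covering with group $\Gamma$, in which the fiber over $o$ has diameter at most $R_0$.
\end{prop}

\begin{proof}
For $j\le0$, let $O_j$ be the set of $x$ from which some chart on $\{j,j+1\}$ has defect less than $\theta$. Call two such charts equivalent at $x$ if they agree with probability greater than $1/2$. By Lemma \ref{compare}, this is an equivalence relation, and $\Gamma$ acts simply transitively on the classes. All these probabilities are continuous in $x$. So $O_j$ is open, and the classes form a principal $\Gamma$-bundle $E_j\to O_j$.

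Suppose that $x\in B(o,R)$ and
\begin{equation}\label{polar}
N(x,t_{j+2})\ge-K^{-L}.
\end{equation}
Put $i=j-L$. By Lemma \ref{raw}, Proposition \ref{all} and \eqref{Nx}, the chart $r_{i,\cdot}(Z_i,\cdot)$ on $[j-1,j+1]$ has mean defect $\lesssim K^{-16}$, seen from $Z_i$. Its defect seen from $x$ is its mean defect seen from an independent copy of $Z_i$. The two copies are at mean distance $\lesssim(nt_i)^{1/2}$, so by Lemma \ref{facts}(b) the two defects differ on average by $\lesssim(K\eta)^{1/2}$. Hence some chart on $[j-1,j+1]$ has defect less than $\theta$ seen from $x$. Therefore $x\in O_{j-1}\cap O_j$. By Lemma \ref{compare}, restriction of such charts defines an isomorphism $E_{j-1}\cong E_j$ over the set where \eqref{polar} holds.

Since $M$ is smooth, \eqref{polar} holds on all of $B(o,R)$ when $j$ is sufficiently negative. For such a $j$, we compute the monodromy of $E_j$. Join a point of $\RR^n$ to each of its $\Gamma$-translates by paths that avoid the fixed subspaces, and dilate these paths by a large factor. They project to loops in the cone on which $N(\cdot,t_2)$ is as close to $0$ as we like. Approximate them by loops of bounded length in $M$. By monotonicity, \eqref{polar} holds on these loops at every level, so there $E_j\cong E_0$.

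Near the image of a point $y$ of one of the paths, a local section of $E_0$ is given by the chart that assigns to $w$ the element moving $\sigma(w)$ closest to $y$. This has small defect, because $r_{01}=\bar r$ outside a negligible event. Replacing $y$ by $\gamma y$ multiplies this chart by $\gamma$. So every element of $\Gamma$ is the monodromy of one of our loops, and $E_j$ is the required covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $R\to\infty$ along the sequence, so slowly that Proposition \ref{cover} applies, $\kappa R^2\to0$, and the rescaled balls $R^{-1}B(o,R)$ still converge to the unit ball of the cone. Rescale the covering in the same way, and let $\tilde o$ lie over $o$. The orbit $\Gamma\tilde o$ has diameter $o(1)$, so
\[\Vol B(\tilde o,\tfrac12)\ge|\Gamma|\Vol B(o,\tfrac12-o(1)).\]
The right side tends to the Euclidean value. By \cite{CC2}, the balls $B(\tilde o,\frac12)$ converge to a Euclidean ball. Along a subsequence, the actions of $\Gamma$ converge to a linear action.

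By \cite{CC1}, there are harmonic maps $u:B(\tilde o,\frac14)\to\RR^n$ converging to the identity. After averaging over $\Gamma$, on a slightly smaller domain, we may suppose that they are equivariant. The canonical Reifenberg theorem of Cheeger, Jiang and Naber \cite{CJN} says that harmonic maps this close to Euclidean coordinates are homeomorphisms onto their images on a smaller ball of fixed radius. The image is open, contains points near $0$, and has boundary near a sphere, so it contains $0$. The unique preimage of $0$ is then fixed by $\Gamma$. This is impossible, since $\Gamma$ is a non-trivial group of deck transformations.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}, \ref{C} and \ref{D}]
We may assume $\varepsilon<1/2$. Let $\Gamma$ act freely on the sphere, with $1<|\Gamma|\le n^{1/2-\varepsilon}$. The eigenvalues of $\gamma\ne1$ are non-trivial roots of unity of order at most $|\Gamma|$, so
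\[|\gamma-1|^2\ge16n/|\Gamma|^2\ge n^{\varepsilon}.\]
Thus Theorem \ref{B} applies, and Theorem \ref{C} follows. An ALE manifold with $\Ric\ge0$ has $\RR^n/\Gamma$ as its blow-down, and is flat by the Bishop--Gromov inequality if $\Gamma$ is trivial. This proves Theorem \ref{A}.

A sequence as in Theorem \ref{D} subconverges to an Einstein orbifold with isolated singularities, and the convergence is smooth away from the points with non-trivial group $\Gamma$ \cite{And,BKN}. At such a point, the Bishop--Gromov inequality gives $1/|\Gamma|\ge n^{-1/2+\varepsilon}$. By Theorem \ref{C}, there are no such points.
\end{proof}

\appendix
\section{The K\"ahler Case}

We justify here two statements from the introduction.

Let $M$ be an ALE K\"ahler manifold in the sense of \cite{HL}, of complex dimension $m\ge3$, with scalar curvature $s\ge0$ and $\Gamma\ne\{1\}$. Then $M$ is a resolution $\pi:M\to\CC^m/\Gamma$ \cite{HL,HRS}, and $K_M=\pi^*K+\sum a_jE_j$, where the sum runs over the exceptional divisors. There is at least one of these, since $\CC^m/\Gamma$ is singular and $\mathbb Q$-factorial. The formula of Hein and LeBrun reads
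\[\mathrm{mass}=\frac{(m-1)!}{(2m-1)\pi^{m-1}}\sum_ja_j\Vol(E_j)+\frac{(m-1)!}{4(2m-1)\pi^m}\int_Ms\,d\mu .\]
If every $\gamma\ne1$ has age greater than $1$, the Reid--Tai criterion \cite{Reid} says that every $a_j$ is positive, and so the mass is positive. On the other hand, an element $\gamma\ne1$ of age at most $1$ satisfies $|\gamma-1|^2\le4\sum\theta_a\le8\pi$. Since each $\theta_a\ge2\pi/|\Gamma|$, it also forces $|\Gamma|\ge m$.

Next, let $m\ge2$, and consider Calabi's ansatz \cite{Cal} $\omega=i\partial\bar\partial f(\log|z|^2)$ on $(\CC^m-0)/\pm1$. Put $y=f'$, and prescribe
\[f''=\varphi(y)=\tfrac2m\,(y-y^{1-m}),\qquad y>1 .\]
Since $\varphi(1)=0$ and $\varphi'(1)=2$, the metric extends to a complete metric on $\mathcal O(-2)\to\CC\PP^{m-1}$. Since $\varphi'+(m-1)\varphi/y=2$, its Ricci form is $(m-2)\,i\partial\bar\partial\log|z|^2\ge0$. Its asymptotic cone has K\"ahler potential a multiple of $|z|^{4/m}$, and is a cone over a Berger metric on $\RR\PP^{2m-1}$. So the obstruction of Theorem \ref{B} depends on the metric of the cone, and not just on its topology.

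\end{document}
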